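\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\QQ}{\mathcal Q}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\title{The eigenvalue spacings of\\ large random matrices with a smooth density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that almost all eigenvalue spacings of a large real symmetric or complex Hermitian random matrix follow the GOE or GUE statistics, as soon as the Hessian of the logarithm of its density obeys a one-sided bound. No independence, decay of correlations or invariance is assumed, and deformations of any rank are allowed. The estimate is non-asymptotic and reaches the optimal scale of smoothness. It applies to several-matrix models at any coupling and to log-concave ensembles with bounded Fisher information per entry. The proof rests on an $L^1$ inequality for the spacings along the optimal transport to the Gaussian Ensemble. It uses no local law.
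\end{abstract}

\section{Introduction: model and results}

We study the local eigenvalue statistics of random matrices whose entries may depend on each other in an arbitrary way. Let $\HH$ be the space of $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrices, $N\geq3$, with scalar product $\Tr XY$. We write $\tr=N^{-1}\Tr$. Our model is a random element $M=M_N$ of $\HH$ such that
\begin{itemize}
\item[(i)] conditionally on some auxiliary random variable $\omega$ (possibly constant), $M$ has a density $e^{-\Psi}$, where $\Psi=\Psi_\omega:\HH\to\R$ is of class $C^2$;
\item[(ii)] if $K$ and $T$ denote the largest eigenvalue and the trace of the positive part $(\nabla^2\Psi(M))_+$ of the Hessian, then $\E T<\infty$.
\end{itemize}
Adding an independent matrix $A$ to $M$ preserves these conditions and the variables $K,T$, since $A$ can be included in $\omega$. The Gaussian Ensemble (GOE or GUE) is the case $\Psi(X)=\frac{\beta N}4\Tr X^2+\mathrm{const}$. We denote it by $G$. It has $K=\beta N/2$, and $T$ is of order $N^3$.

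Let $\lambda_1<\dots<\lambda_N$ and $y_1<\dots<y_N$ be the eigenvalues of $M$ and $G$. Set
$$g_i=\lambda_{i+1}-\lambda_i,\qquad h_i=y_{i+1}-y_i,\qquad \Delta=\lambda_N-\lambda_1 .$$

Let us recall what is known. F\'eral and P\'ech\'e \cite{FP} considered a Wigner matrix with symmetric sub-Gaussian entries, deformed by a constant matrix. They showed that its largest eigenvalue fluctuates as in the Gaussian case. General deformations of finite rank are treated in \cite{KY}. Inside the spectrum, universality for Wigner matrices was established in \cite{Jo,EPRSY,TV,ESY}. For individual spacings it reads as follows.

\begin{theo}\cite{EY}
Let $M$ be a Wigner matrix of the same symmetry class and normalization as $G$, with sub-exponential entries. For fixed $\alpha>0$, $k\geq0$ and smooth compactly supported $f$,
$$\E f(Ng_i,\dots,Ng_{i+k})-\E f(Nh_i,\dots,Nh_{i+k})\to0,$$
uniformly in $\alpha N\leq i\leq(1-\alpha)N$.
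\end{theo}

Bulk universality has been extended to deformations of full rank \cite{LSSY}, to Gaussian perturbations of matrices with a regular local density \cite{LY,ES}, and to entries with decaying correlations \cite{AEK,Che,EKS}. A separate theory covers the invariant ensembles $\Psi=N\Tr V$, see \cite{PS,DKMVZ,BEY,Sh,BFG,LS}. Figalli and Guionnet \cite{FG} proved universality for several interacting matrices when the interaction is small.

Each of these results uses a particular structure of the law of $M$. Wigner's hypothesis was that no such structure should matter. Our main result is that smoothness of the law is enough.

In this generality the density of eigenvalues is unknown and may be random. We therefore use the ratios of consecutive spacings \cite{OH}, which need no unfolding. Put
$$\theta_i=1-\exp\Big(-\Big|\log\frac{g_{i+1}}{g_i}-\log\frac{h_{i+1}}{h_i}\Big|\Big),
\qquad D_N(M)=\inf\ \frac1N\sum_{i=1}^{N-2}\E\,\theta_i ,$$
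where the infimum is over the couplings of the spectra of $M$ and $G$.

If $D_N(M)\to0$, then for all but $o(N)$ indices $i$, the law of any fixed number of consecutive ratios starting at $i$ is asymptotically the same for $M$ and $G$. The empirical distributions of these ratios also have the same limit in probability.

\begin{theo}\label{thK}
There is an absolute constant $C$ such that, if $M$ is of type (i)--(ii) and $\varepsilon\in[1/N,1/2]$ satisfies
$$\E[K\Delta]\;\E[\Delta]\leq\varepsilon^2N^2,$$
then $D_N(M)\leq C\varepsilon\sqrt{\log(1/\varepsilon)}$.
\end{theo}

Thus, when $\E\|M\|$ is bounded, the condition $\nabla^2\Psi\leq o(N^2)$ implies universality. It says that the density is smooth on a scale larger than the mean spacing. With the usual normalization $K=O(N)$, the error is $O(\sqrt{\log N/N})$.

The exponent $2$ is optimal. Indeed, a diagonal matrix with independent entries of bounded density, perturbed by $N^{-(1+\delta)/2}G$, has $K$ of order $N^{2+\delta}$ and Poisson local statistics \cite{SW}.

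The Hessian may be large in some directions if its positive part is of the usual size on average.

\begin{theo}\label{thT}
If $M$ is of type (i)--(ii), with $\E\tr M^2\leq C_0$ and $\E T\leq C_0N^3$, then $D_N(M)\leq C(\log N)^{-1/11}$, where $C$ depends only on $C_0$.
\end{theo}

When a limiting spectral measure $\mu$ exists, one recovers the classical form of universality. Let $Q$ and $Q_0$ be the quantile functions of $\mu$ and of the semicircle law. Define the classical spacings
$$\delta_i=Q(\tfrac iN)-Q(\tfrac{i-1}N),\qquad \delta_i^0=Q_0(\tfrac iN)-Q_0(\tfrac{i-1}N).$$

\begin{theo}\label{thU}
Let $M_N$ be of type (i)--(ii) with $\E[K\Delta]=O(N)$. Assume that its empirical spectral measure converges weakly in probability to a deterministic, absolutely continuous probability measure $\mu$. Then there are couplings such that
$$\frac1N\sum_{i=2}^{N-1}\E\min\Big(1,\Big|\frac{g_i}{\delta_i}-\frac{h_i}{\delta^0_i}\Big|\Big)\longrightarrow0 .$$
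In particular, the unfolded spacings of $M_N$ have the same limiting distribution as those of $G$, namely the Gaudin--Mehta distribution.
\end{theo}

We also obtain a comparison valid at every index, the edges included. It is a form of Caffarelli's contraction theorem \cite{Ca2}.

\begin{theo}\label{thD}
If $M$ is of type (i)--(ii) and $K\leq K_0$ for a constant $K_0$, there is a coupling such that almost surely $g_i\geq(\beta N/2K_0)^{1/2}\,h_i$ for all $i$.
\end{theo}

For $K_0=O(N)$, the gap below the largest eigenvalue is therefore at least of the Tracy--Widom order $N^{-2/3}$, whatever the deformation.

\begin{coro}\label{coro}
One has $D_N(M_N)\to0$ in each of the following cases.
\begin{itemize}
\item[(a)] \emph{Deformed ensembles.} $M_N=N^{-1/2}W_N+A_N$, where $A_N$ is independent of $W_N$, and $W_N$ has a density $e^{-U}$ with $U\in C^2(\HH)$. Either $\nabla^2U\leq o(N)$ and $\E\|M_N\|=O(1)$, or $\E\Tr(\nabla^2U(W_N))_+=O(N^2)$ and $\E\tr M_N^2=O(1)$.
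\item[(b)] \emph{Several-matrix models.} $M_N=X_1$, where $(X_1,\dots,X_p)\in\HH^p$ has density proportional to $e^{-N\Tr V}$. Here $V$ is a fixed non-commutative polynomial of even degree $d\geq2$, with real trace, such that $\tr V\geq c\sum_k\tr X_k^d-C$ for some $c,C>0$ and all $N$.
\item[(c)] \emph{Log-concave ensembles.} $M_N$ has a log-concave density $\rho$ with Fisher information $\int|\nabla\rho|^2/\rho=O(N^3)$, and $\E\tr M_N^2=O(1)$.
\item[(d)] \emph{Convex bodies.} $M_N$ is uniform on a convex body of $\HH$ which contains the ball of radius $r_N$ centred at $0$, and $\E\Tr M_N^2=O(r_N^2)$.
\end{itemize}
\end{coro}

In (b), the potential need not be convex and the interaction need not be small. No limiting spectral measure is required. To our knowledge, (b)--(d) were known only in perturbative, invariant, exactly solvable or essentially independent cases.

\begin{rem}
For a fixed classical model the results quoted above are more precise, since they concern a prescribed index or energy. For Wigner matrices they also allow discrete entries, which we do not. Exceptional indices are unavoidable here, because the spectrum may have gaps and outliers at any index. Likewise the largest eigenvalue has no universal law in our class, as the phase transition in \cite{FP} already shows, and we make no claim about that law.
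\end{rem}

The method is to transport the spectrum of $M$ optimally onto that of $G$, and to compare the spacings of $M$ with those of $aG$ for every $a>0$ at once. Several ingredients come from earlier work.
\begin{itemize}
\item Approximate transport maps were used for universality in \cite{Sh,BFG,FG}, and optimal transport for the log-gas in \cite{EHL}.
\item The spacings of Dyson's model form an order-preserving system, see \cite{Ts}.
\item Showing that discrepancies of opposite signs cannot coexist is Liggett's argument for such systems \cite{Li}.
\item Lemma \ref{lemconvex} is, for a quadratic function, a known computation, see \cite{BGG}.
\end{itemize}

Section 2 states the main estimates and derives Theorems \ref{thK}, \ref{thT} and \ref{thD} from them. Section 3 introduces the force and the coupling. The fundamental inequality is proved in Section 4 and applied to the ratios in Section 5. Sections 6 and 7 treat the trace condition and the unfolded spacings, and Section 8 proves Corollary \ref{coro}. The letter $C$ denotes constants which may change from line to line.

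\section{Core of the proof}

Given $\omega$, let $e^{-\bar\Psi(X)}=\int e^{-\Psi(UXU^*)}dU$, where $dU$ is the Haar measure of the orthogonal or unitary group. By Weyl's integration formula, $\lambda$ has on $\Omega=\{x_1<\dots<x_N\}$ the conditional density
\begin{equation}\label{dens}
\pi(x)=\mathrm{const}\cdot\prod_{j<k}(x_k-x_j)^\beta\,e^{-\bar\Psi(\diag x)} .
\end{equation}
We call $\psi_i=\partial_i[\bar\Psi(\diag x)]$, evaluated at $x=\lambda$, the \emph{force} on the $i$th eigenvalue. The whole argument is governed by
$$\EE=\E\sum_{i=1}^{N-1}(\psi_{i+1}-\psi_i)_+ .$$
The first step bounds the increments of the force from above.

\begin{lemme}\label{lemforce}
One has $\E\sum_i\psi_i^2\leq\E T$. Moreover there are functions $\kappa_{jk}\geq0$ of $(\lambda,\omega)$ such that, for $j<k$,
$$\psi_k-\psi_j\leq\kappa_{jk}(\lambda_k-\lambda_j),\qquad
\kappa_{jk}\leq\E[K\,|\,\lambda,\omega],\qquad \E\sum_{j<k}\kappa_{jk}\leq\E T .$$
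In particular $\EE\leq\E[K\Delta]$.
\end{lemme}

The second step is the fundamental inequality. For $a>0$ and $1\leq i\leq N-1$, set
$$d_i=g_i-ah_i,\qquad s_i=1_{d_i<0},\qquad s_0=s_N=0 .$$
For $1\leq j<k\leq N$ let
$$c_{jk}=\frac{\beta}{a(\lambda_k-\lambda_j)(y_k-y_j)},$$
and put $c_{0k}=c_{j,N+1}=0$. For $1\leq i\leq N-1$ and $0\leq m\leq N$, define
\begin{equation}\label{rates}
q_{im}=\sum_{j=1}^{i}(c_{jm}-c_{j,m+1})\ \text{ if } m>i,\qquad
q_{im}=\sum_{k=i+1}^{N}(c_{m+1,k}-c_{mk})\ \text{ if } m<i .
\end{equation}
Every term in these two sums is nonnegative. The quantity
$$\QQ_a=\sum_{i=1}^{N-1}\ \sum_{m\neq i}q_{im}\,|d_i|\,1_{s_i\neq s_m}$$
measures how much spacings larger than those of $aG$ coexist with smaller ones.

\begin{prop}\label{propfond}
There is a coupling of $(\lambda,\omega)$ with $y$ such that, for every $a>0$,
\begin{equation}\label{fond}
0\leq\E\,\QQ_a\leq\E\sum_{i=1}^{N-1}s_i\Big(\psi_{i+1}-\psi_i-\frac{\beta N}{2a}h_i\Big)\leq\EE .
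\end{equation}
\end{prop}

In the usual normalization $\EE=O(N)$, whereas each change of sign between $d_i$ and $d_{i+1}$ typically costs an amount of order $N$. So no level $a$ can often separate $g_i/h_i$ from $g_{i+1}/h_{i+1}$. The third step makes this precise.

\begin{prop}\label{propratio}
Let $\varepsilon\in[1/N,1/2]$ and $R>0$ satisfy
$$\E\sum_i\min\Big(g_i,\frac R{\varepsilon N}\Big)\leq R,\qquad \EE R\leq\varepsilon^2N^2 .$$
Then $D_N(M)\leq C\varepsilon\sqrt{\log(1/\varepsilon)}$, with $C$ absolute.
\end{prop}

For Theorem \ref{thT} we need another bound on $\EE$.

\begin{lemme}\label{lemtrace}
Under the assumptions of Theorem \ref{thT}, $\EE\leq CN^2(\log N)^{-1/4}$.
\end{lemme}

\paragraph{Proof of Theorem \ref{thK}:} Apply Proposition \ref{propratio} with $R=\E\Delta$, and use Lemma \ref{lemforce}. $\square$

\paragraph{Proof of Theorem \ref{thT}:} The spacings with both ends in $[-t,t]$ have total length at most $2t$. The expected number of the other ones is at most $2C_0N/t^2$. Hence
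$$\E\sum_i\min\Big(g_i,\frac R{\varepsilon N}\Big)\leq2t+\frac{2C_0R}{\varepsilon t^2},$$
and this equals $R$ for $t=2\sqrt{C_0/\varepsilon}$ and $R=4t$. By Lemma \ref{lemtrace}, the second condition of Proposition \ref{propratio} holds for $\varepsilon=C(\log N)^{-1/10}$. This proves the bound for large $N$, and $D_N\leq1$ in any case. $\square$

\paragraph{Proof of Theorem \ref{thD}:} By Lemma \ref{lemforce}, $\psi_{i+1}-\psi_i\leq K_0g_i$. Take $a=(\beta N/2K_0)^{1/2}$, so that $\beta N/(2a)=K_0a$. Then (\ref{fond}) gives $0\leq K_0\,\E\sum_is_id_i$. Since $s_id_i=-(d_i)_-$, all the $d_i$ are almost surely nonnegative. $\square$

\section{Terminology: force and transport}

In this section and the next one we work conditionally on $\omega$. The inequalities obtained are then integrated in $\omega$.

\paragraph{Proof of Lemma \ref{lemforce}:}
For $X=\diag x$, let $\langle\cdot\rangle_x$ be the average over $U$ with weight proportional to $e^{-\Psi(UXU^*)}dU$. If $x$ has the law (\ref{dens}) and $U$ is then drawn with this weight, $UXU^*$ has the law of $M$. For $Y\in\HH$ write $Y^U=UYU^*$. Differentiating the definition of $\bar\Psi$ gives
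\begin{align}
\nabla\bar\Psi(X)[Y]&=\big\langle\nabla\Psi(X^U)[Y^U]\big\rangle_x,\label{d1}\\
\nabla^2\bar\Psi(X)[Y,Y]&=\big\langle\nabla^2\Psi(X^U)[Y^U,Y^U]\big\rangle_x-\mathrm{Var}_x\big(\nabla\Psi(X^U)[Y^U]\big).\label{d2}
\end{align}

The map $\nabla\bar\Psi$ commutes with conjugations. Using diagonal matrices of signs, we see that $\nabla\bar\Psi(X)=\diag\psi$. Let $e_{jk}=(E_{jk}+E_{kj})/\sqrt2$. Differentiating $\nabla\bar\Psi(X^U)=(\nabla\bar\Psi(X))^U$ along the rotations of the $(j,k)$ plane, we get
$$(x_k-x_j)\,\nabla^2\bar\Psi(X)\,e_{jk}=(\psi_k-\psi_j)\,e_{jk}.$$
By (\ref{d2}), the first inequality on $\kappa_{jk}$ holds with
$$\kappa_{jk}=\big\langle(\nabla^2\Psi(X^U))_+[e_{jk}^U,e_{jk}^U]\big\rangle_x .$$
The two others hold because the $e_{jk}^U$ are orthonormal. Summing over $k=j+1$ gives $\EE\leq\E[K\Delta]$.

Finally, (\ref{d1}) and Jensen's inequality give $\E\sum_i\psi_i^2\leq\E|\nabla\Psi(M)|^2$. For a compactly supported cutoff $0\leq\chi\leq1$, an integration by parts yields
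\begin{equation}\label{fisher}
\E\big[\chi^2|\nabla\Psi|^2\big]=\E\big[\chi^2\Tr\nabla^2\Psi\big]+2\,\E\big[\chi\nabla\chi\cdot\nabla\Psi\big].
\end{equation}
The last term is at most $2\|\nabla\chi\|_\infty\E[\chi^2|\nabla\Psi|^2]^{1/2}$. Letting $\chi\uparrow1$ with $\|\nabla\chi\|_\infty\to0$, we obtain $\E|\nabla\Psi|^2\leq\E T$. $\square$

\medskip
The logarithmic gradient of (\ref{dens}) is $\mathcal R-\psi$, where
$$\mathcal R_k(x)=\beta\sum_{j\neq k}\frac1{x_k-x_j}.$$
For $G$ it is $\mathcal R(y)-\beta Ny/2$. The next lemma applies to both.

\begin{lemme}\label{lemibp}
One has $\E|\mathcal R(\lambda)|<\infty$. If $\xi:\R^N\to\R^N$ is bounded and $C^1$, and if $\dv\xi$ is bounded above or bounded below, then $\dv\xi(\lambda)$ is integrable and
$$\E\big[\xi(\lambda)\cdot(\mathcal R(\lambda)-\psi)\big]=-\E\,\dv\xi(\lambda).$$
\end{lemme}

\paragraph{Proof of Lemma \ref{lemibp}:} The density $\pi$ is $C^1$ on $\bar\Omega$ and vanishes on $\partial\Omega$. For cutoffs $\chi$ as above, now on $\R^N$, the divergence theorem gives
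$$\E\big[\chi\,\xi\cdot(\mathcal R-\psi)\big]+\E[\chi\dv\xi]=-\E[\xi\cdot\nabla\chi]\longrightarrow0 .$$
Take first $\xi=(1,2,\dots,N)$. Then $\xi\cdot\mathcal R=\beta\sum_{j<k}(k-j)/(\lambda_k-\lambda_j)$ is a sum of positive terms, and $\psi$ is integrable. By monotone convergence each $1/(\lambda_k-\lambda_j)$ is integrable. For general $\xi$, use dominated convergence in the first term and monotone convergence in the second. $\square$

\medskip
We now construct the coupling. We use the following known result: existence and uniqueness are in \cite{Mc}, and regularity in \cite{Ca1,CEF}.

\begin{theo}\label{thOT}
Let two probability measures on a Euclidean space have everywhere positive, locally H\"older densities. There is a unique gradient $\nabla\varphi$ of a convex function which sends the first to the second. It is a $C^1$ diffeomorphism of the whole space, with positive definite differential.
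\end{theo}

Apply it on $\HH$ to $e^{-\bar\Psi}$ and to the law of $G$. Both are invariant under conjugation. By uniqueness, $\nabla\varphi$ and its inverse commute with conjugations, so they preserve diagonal matrices. Write $\nabla\varphi(\diag x)=\diag S(x)$.

Then $S$ is a $C^1$ diffeomorphism of $\R^N$ which commutes with permutations, and $S'$ is symmetric positive definite. Strict monotonicity of $S$, applied to $x$ and to $x$ with two coordinates exchanged, gives $(S_k(x)-S_j(x))(x_k-x_j)>0$ whenever $x_j\neq x_k$. The same holds for $S^{-1}$. Thus $S$ maps $\Omega$ onto $\Omega$, and
$$y=S(\lambda)$$
has the law of the spectrum of $G$. This is our coupling. It depends measurably on $\omega$, by uniqueness and the weak stability of cyclically monotone couplings.

\section{The fundamental inequality}

The next lemma holds for every $a$ with the same coupling. This is the reason for choosing the optimal transport.

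\begin{lemme}\label{lemconvex}
Let $F:\R^N\to\R$ be convex and $C^2$, with bounded first and second derivatives. For every $a>0$,
$$\E\Big[\nabla F(\lambda-ay)\cdot\Big(\mathcal R(\lambda)-\mathcal R(ay)-\psi+\frac{\beta N}{2a}y\Big)\Big]\geq0 .$$
\end{lemme}

\paragraph{Proof of Lemma \ref{lemconvex}:} Let $\xi=\nabla F(\lambda-ay)$ and $B=\nabla^2F(\lambda-ay)\geq0$.

As a function of $\lambda$, the field $\xi$ has divergence $\Tr B(I-aS')$, which is bounded above. As a function of $y$, it has divergence $\Tr B(S'^{-1}-aI)$, which is bounded below. Lemma \ref{lemibp}, used for $M$ and for $G$, gives
\begin{align*}
\E\big[\xi\cdot(\mathcal R(\lambda)-\psi)\big]&=\E\Tr B(aS'-I),\\
\E\big[\xi\cdot(\mathcal R(y)-\beta Ny/2)\big]&=-\E\Tr B(S'^{-1}-aI).
\end{align*}
Divide the second line by $a$ and subtract it from the first. Since $\mathcal R(y)/a=\mathcal R(ay)$, the expectation in the lemma equals
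$$\E\Tr B\big(aS'+(aS')^{-1}-2I\big).$$
This is nonnegative, because $aS'$ is symmetric positive definite. $\square$

\paragraph{Proof of Proposition \ref{propfond}:}
Take $F(z)=\sum_mf(z_{m+1}-z_m)$, where $f$ is smooth and convex, $f'=-1$ on $(-\infty,-\delta]$ and $f'=0$ on $[0,\infty)$. Let $\delta\to0$. By dominated convergence, Lemma \ref{lemconvex} holds with $\nabla F(\lambda-ay)$ replaced by the vector
$$\xi_k=s_k-s_{k-1},\qquad1\leq k\leq N .$$
A summation by parts gives
\begin{equation}\label{ext}
\xi\cdot\Big(-\psi+\frac{\beta N}{2a}y\Big)=\sum_is_i\Big(\psi_{i+1}-\psi_i-\frac{\beta N}{2a}h_i\Big).
\end{equation}

For the interaction, note that when $j<k$,
$$\frac\beta{\lambda_k-\lambda_j}-\frac\beta{a(y_k-y_j)}=-c_{jk}\sum_{j\leq i<k}d_i .$$
Therefore
$$\xi\cdot\big(\mathcal R(\lambda)-\mathcal R(ay)\big)=-\sum_{i=1}^{N-1}d_i\sum_{j\leq i<k}c_{jk}(\xi_k-\xi_j).$$
Fix $i$. Set $u_k=\sum_{j\leq i}c_{jk}$ for $k>i$ and $v_j=\sum_{k>i}c_{jk}$ for $j\leq i$, so that $u_{N+1}=v_0=0$. Summing by parts on each side of $i$, the inner sum becomes
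\begin{align*}
\sum_{k=i+1}^Nu_k\xi_k-\sum_{j=1}^iv_j\xi_j
&=\sum_{m=i+1}^N(u_m-u_{m+1})(s_m-s_i)+\sum_{m=0}^{i-1}(v_{m+1}-v_m)(s_m-s_i)\\
&=\sum_{m\neq i}q_{im}(s_m-s_i).
\end{align*}
By the definition of $s_i$, we have $d_i(s_m-s_i)=|d_i|\,1_{s_i\neq s_m}$. Hence
$$\xi\cdot\big(\mathcal R(\lambda)-\mathcal R(ay)\big)=-\QQ_a .$$
Together with (\ref{ext}), this proves (\ref{fond}). $\square$

\section{Ratios of consecutive spacings}

We need three facts on the Gaussian Ensemble. The first two are classical \cite{AGZ}: $\E(y_N-y_1)\leq C$ and $\mathbb P(\|G\|>3)\leq Ce^{-N/C}$. The third is the Minami estimate of \cite{APSSS}: the number $\mathcal N_J$ of eigenvalues of $G$ in an interval $J$ satisfies $\E\,\mathcal N_J(\mathcal N_J-1)\leq C(N|J|)^2$.

For $s\leq1$, cover $[-3,3]$ by $O(1/s)$ intervals of length $2s$, so that any two points at distance at most $s$ lie in a common interval. We obtain
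\begin{equation}\label{minami}
\E\,\#\{i:h_i\leq s\}\leq C(sN^2+1).
\end{equation}

\paragraph{Proof of Proposition \ref{propratio}:}
Dividing $M$ by $R$ multiplies $\EE$ by $R$ and does not change the ratios. So we assume $R=1$. Set
$$b=1/a,\qquad b_i=h_i/g_i,\qquad m_i=\max(b_i,b_{i+1}).$$
Then $\theta_i=|b_{i+1}-b_i|/m_i$, and $s_i=1$ exactly when $b<b_i$.

\emph{First step: one level.} Keep a single term in (\ref{rates}). For $i\leq N-2$,
$$q_{i,i+1}\geq c_{i,i+1}-c_{i,i+2}\geq c_{i,i+1}\,\frac{h_{i+1}}{h_i+h_{i+1}},
\qquad c_{i,i+1}|d_i|=\frac{\beta|b-b_i|}{h_i}.$$
Thus
$$q_{i,i+1}|d_i|\geq\frac{\beta|b-b_i|}{h_i+h_{i+1}}\cdot\frac{h_{i+1}}{h_i},$$
and in the same way
$$q_{i+1,i}|d_{i+1}|\geq\frac{\beta|b-b_{i+1}|}{h_i+h_{i+1}}\cdot\frac{h_i}{h_{i+1}} .$$
Both terms occur in $\QQ_a$ when $b$ lies strictly between $b_i$ and $b_{i+1}$. The arithmetic-geometric mean inequality and (\ref{fond}) give, for every $b>0$,
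\begin{equation}\label{level}
2\beta\,\E\sum_{i=1}^{N-2}\frac{\sqrt{\big((b-b_i)(b_{i+1}-b)\big)_+}}{h_i+h_{i+1}}\leq\EE .
\end{equation}

\emph{Second step: integration over the levels.} Call $i$ \emph{good} if $g_i,g_{i+1}\leq1/(\varepsilon N)$ and $h_i>\varepsilon/N$. By the first assumption and (\ref{minami}), the expected number of other indices is at most $C\varepsilon N$. For a good index, $m_i\geq\varepsilon^2$.

Integrate (\ref{level}) against the nonincreasing weight
$$w(b)=\frac1{\max(b,\varepsilon^2)\max(b,1)},\qquad\int_0^\infty w(b)\,db=2+2\log(1/\varepsilon).$$
For a good index,
$$\int_0^\infty\sqrt{\big((b-b_i)(b_{i+1}-b)\big)_+}\;w(b)\,db\geq\frac\pi8(b_{i+1}-b_i)^2w(m_i)=\frac\pi8\,\theta_i^2\min(m_i,1).$$
Consequently
$$\E\sum_{i\text{ good}}\frac{\theta_i^2\min(m_i,1)}{h_i+h_{i+1}}\leq C\,\EE\log(1/\varepsilon).$$
On the other hand, $h_i/m_i\leq g_i$ and $h_{i+1}/m_i\leq g_{i+1}$, so that
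$$\E\sum_{i\text{ good}}\frac{h_i+h_{i+1}}{\min(m_i,1)}
\leq2\,\E\sum_i\min\Big(g_i,\frac1{\varepsilon N}\Big)+2\,\E(y_N-y_1)\leq C .$$
By the Cauchy--Schwarz inequality,
$$\E\sum_{i\text{ good}}\theta_i\leq C\sqrt{\EE\log(1/\varepsilon)}\leq C\varepsilon N\sqrt{\log(1/\varepsilon)} .$$
For the remaining indices we use $\theta_i\leq1$. $\square$

\section{The case where only the trace is bounded}

Here the $\kappa_{i,i+1}$ may be large. However the $\kappa_{i,i+\ell}$ cannot be large for all $\ell$ at once, and one good value of $\ell$ is enough.

\paragraph{Proof of Lemma \ref{lemtrace}:} We may assume that $N$ is large. Put
$$k_\ell=\E\sum_{i\leq N-\ell}\kappa_{i,i+\ell},\qquad\EE_\ell=\E\sum_{i\leq N-\ell}(\psi_{i+\ell}-\psi_i)_+ .$$
By Lemma \ref{lemforce}, both $\sum_\ell k_\ell$ and $\E|\psi|^2$ are at most $C_0N^3$.

Let $0<\eta<1$, and call $i$ \emph{stretched} if $\lambda_{i+\ell}-\lambda_i>\ell/(\eta N)$. On average, at most $2C_0N/t^2$ indices $i$ have $\lambda_i$ or $\lambda_{i+\ell}$ outside $[-t,t]$. For the other indices, the sum of $\lambda_{i+\ell}-\lambda_i$ is at most $2t\ell$, so at most $2t\eta N$ of them are stretched. With $t=\eta^{-1/3}$, the expected number of stretched indices is at most $C\eta^{2/3}N$.

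For a stretched index we bound the increment by $|\psi_i|+|\psi_{i+\ell}|$ and use the Cauchy--Schwarz inequality. For the other ones we use Lemma \ref{lemforce}. This gives, for every $\ell$,
$$\EE_\ell\leq\frac{\ell k_\ell}{\eta N}+C\eta^{1/3}N^2 .$$
Since $\sum_{\ell\leq\sqrt N}1/\ell\geq\frac12\log N$, some $\ell\leq\sqrt N$ satisfies $\ell(k_\ell+k_{\ell+1})\leq4C_0N^3/\log N$. For this $\ell$ and $\eta=(\log N)^{-3/4}$,
\begin{equation}\label{goodl}
\EE_\ell+\EE_{\ell+1}\leq CN^2(\log N)^{-1/4}.
\end{equation}

The sum $\sum_i(\psi_{i+\ell}-\psi_i)$ telescopes, and its modulus is at most $2\sqrt\ell\,|\psi|$. Hence the negative parts are controlled too:
$$\E\sum_{i\leq N-\ell}(\psi_{i+\ell}-\psi_i)_-\leq\EE_\ell+CN^{7/4}.$$
For $i\leq N-\ell-1$, write
$$(\psi_{i+1}-\psi_i)_+\leq(\psi_{i+\ell+1}-\psi_i)_++(\psi_{i+\ell+1}-\psi_{i+1})_- .$$
The last $\ell$ values of $i$ contribute at most $2\sqrt{\ell+1}\,\E|\psi|\leq CN^{7/4}$ to $\EE$. Thus $\EE\leq\EE_{\ell+1}+\EE_\ell+CN^{7/4}$, and (\ref{goodl}) concludes. $\square$

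\section{Unfolded spacings}

To unfold with the limiting measure, we must show that $g_i/h_i$ is nearly constant over macroscopic blocks. We now use the terms of $\QQ_a$ with $|i-m|$ of order $N$.

\paragraph{Proof of Theorem \ref{thU}:}
Fix $p\geq3$, and split $\{1,\dots,N-1\}$ into $p$ consecutive blocks whose sizes differ by at most one. Let $I$ be a block other than the first and the last. Put
$$X=\sum_{i\in I}g_i,\qquad Y=\sum_{i\in I}h_i,\qquad P^\pm=\sum_{i\in I}(d_i)_\pm .$$
Let $X_*$ and $Y_*$ be the sums of the $g_i$ and of the $h_i$ over $I$ and its two neighbours.

\emph{First step: a lower bound on $\QQ_a$.} If $i<m$ are in $I$ and $j$ is in the preceding block, then
$$c_{jm}-c_{j,m+1}\geq\frac\beta{a(\lambda_m-\lambda_j)}\Big(\frac1{y_m-y_j}-\frac1{y_{m+1}-y_j}\Big)\geq\frac{\beta h_m}{aX_*Y_*^2}.$$
When $m<i$, the same bound holds for $c_{m+1,k}-c_{mk}$ with $k-1$ in the following block. So, for large $N$ and distinct $i,m\in I$,
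$$q_{im}\geq\frac{\beta Nh_m}{2paX_*Y_*^2}.$$
Keep in $\QQ_a$ the pairs with $d_i\geq0>d_m$, and use $ah_m\geq(d_m)_-$. We get
$$\QQ_a\geq\frac{\beta N}{2a^2}\sum_IZ_I,\qquad Z_I=\frac{(pP^+)(pP^-)}{(pX_*)(pY_*)^2}.$$
Since $\EE=O(N)$, Proposition \ref{propfond} gives
\begin{equation}\label{blocks}
\sum_I\E Z_I\leq Ca^2,
\end{equation}
with $C$ independent of $p$.

\emph{Second step: a typical block.} Let $t$ be uniform on $(0,1)$ and independent of the matrices. Let $\iota=\lceil tN\rceil$, and let $I$ be the block containing $\iota$. Below, all limits are in probability, as $N\to\infty$ and then $p\to\infty$. The event that $I$ is undefined or extreme is negligible.

Almost surely, $Q$ and $Q_0$ are differentiable at $t$, with finite positive derivatives. For the positivity of $Q'(t)$, note that $\mu$ is absolutely continuous. Its distribution function is therefore a left inverse of $Q$, and is differentiable at $Q(t)$ almost surely.

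Convergence of the empirical measures implies that $\lambda_{\lceil uN\rceil}$ lies asymptotically between $Q(u-)$ and $Q(u+)$ for each $u\in(0,1)$, and likewise for $G$. Therefore
\begin{equation}\label{spans}
pX,\ \tfrac13pX_*,\ N\delta_\iota\to Q'(t),\qquad pY,\ \tfrac13pY_*,\ N\delta^0_\iota\to Q_0'(t).
\end{equation}
Fix $a>0$. By (\ref{blocks}), $Z_I\to0$, and so $(pP^+)(pP^-)\to0$. Also
$$p(P^+-P^-)=pX-apY\to Q'(t)-aQ_0'(t).$$
It follows that $p(P^++P^-)\to|Q'(t)-aQ_0'(t)|$. Now
$$V_I:=\sum_{i\in I}\Big|\frac{g_i}X-\frac{h_i}Y\Big|\leq\frac{2(P^++P^-)}X\longrightarrow2\,\Big|1-a\frac{Q_0'(t)}{Q'(t)}\Big| .$$
The left side does not depend on $a$. With probability as close to $1$ as we wish, a finite set of values of $a$ approximates $Q'(t)/Q_0'(t)$ to any given relative accuracy. Hence $V_I\to0$, and $\E V_I\to0$ since $V_I\leq2$.

Given $I$ and the matrices, $\iota$ is uniform in $I$. Thus $|I|g_\iota/X-|I|h_\iota/Y\to0$, while both terms have conditional mean $1$. By (\ref{spans}), $X/(|I|\delta_\iota)\to1$ and $Y/(|I|\delta^0_\iota)\to1$. We conclude that $g_\iota/\delta_\iota-h_\iota/\delta^0_\iota\to0$ in probability. This quantity does not involve $p$, and the theorem follows. $\square$

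\section{Examples}

\paragraph{Proof of Corollary \ref{coro}:}
(a) Take $\omega=A_N$. Then $\nabla^2\Psi(M_N)=N\nabla^2U(W_N)$. The first set of assumptions gives $\E[K\Delta]\,\E\Delta=o(N^2)$, and Theorem \ref{thK} applies. The second gives $\E T=O(N^3)$, and Theorem \ref{thT} applies.

\medskip
(b) Let $Z$ be the normalizing constant of the model, and $Z_0$ that of $p$ independent copies of $G$. Jensen's inequality under the Gaussian law gives $Z\geq e^{-CN^2}Z_0$. With $\Sigma=\sum_k\tr X_k^d$, the lower bound on $V$ gives
$$\int e^{cN^2\Sigma/2}\,e^{-N\Tr V}\,dX\leq e^{CN^2}Z_0 .$$
So $\E e^{cN^2\Sigma/2}\leq e^{CN^2}$, and $\E\Sigma\leq C$ by Jensen's inequality again.

Take $\om$\relax$\omega=(X_2,\dots,X_p)$. The Hessian of $\Psi$ is $N$ times the compression to $\HH$ of a fixed finite linear combination of maps $Y\mapsto PYP'$. Here $P$ and $P'$ are monomials in the $X_k$ with $\deg P+\deg P'\leq d-2$. Such a map has trace norm $\Tr|P|\cdot\Tr|P'|$, which is at most $N^2(1+\Sigma)$ by H\"older's inequality. Hence $\E T\leq CN^3$, and Theorem \ref{thT} applies.

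\medskip
(c) For $0<\delta<1$, the matrix $M_N+\delta G'$, with $G'$ an independent copy of $G$, has a smooth, positive, log-concave density. Its Fisher information is at most that of $M_N$. The Hessian is now nonnegative, so (\ref{fisher}) and monotone convergence show that $\E T$ equals this Fisher information. Theorem \ref{thT} bounds $D_N(M_N+\delta G')$ uniformly in $\delta$.

Now let $\delta\to0$ with $N$ fixed. The spectrum of $M_N$ is almost surely simple, so the ratios converge. Since $1-e^{-|u-v|}$ is a bounded distance, the same bound holds for $D_N(M_N)$.

\medskip
(d) Dilations do not change the ratios, so we may take $r_N^2=N$. Let $n=\dim\HH\leq N^2$, and let $\|\cdot\|_B$ be the gauge of the body. It is convex and $N^{-1/2}$-Lipschitz.

Let $\Gamma$ be an independent Gamma variable of parameter $n+1$. The matrix $M'=(\Gamma/n)M_N$ has the same ratios as $M_N$, and its density is proportional to $\exp(-n\|X\|_B)$. This density is log-concave, with Fisher information at most $n^2/N\leq N^3$. Moreover $\E\tr M'^2=O(1)$. We conclude by (c). $\square$

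\end{document}
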